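\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\nc}{\newcommand}
\nc{\fg}{\mathfrak g}\nc{\fh}{\mathfrak h}\nc{\fn}{\mathfrak n}
\nc{\fu}{\mathfrak u}\nc{\fb}{\mathfrak b}\nc{\fsl}{\mathfrak{sl}}
\nc{\fgl}{\mathfrak{gl}}\nc{\fosp}{\mathfrak{osp}}
\nc{\CC}{\mathbb C}\nc{\ZZ}{\mathbb Z}\nc{\QQ}{\mathbb Q}\nc{\RR}{\mathbb R}\nc{\NN}{\mathbb N}
\nc{\cI}{\mathcal I}\nc{\cF}{\mathcal F}\nc{\cE}{\mathcal E}\nc{\cD}{\mathcal D}
\nc{\cC}{\mathcal C}\nc{\cY}{\mathcal Y}\nc{\sL}{\mathsf L}\nc{\sM}{\mathsf M}
\nc{\DS}{\operatorname{DS}}\nc{\ch}{\operatorname{ch}}\nc{\htt}{\operatorname{ht}}
\nc{\slp}{\operatorname{sl}}\nc{\Sk}{\operatorname{Sk}}\nc{\ad}{\operatorname{ad}}
\nc{\Hom}{\operatorname{Hom}}\nc{\Ext}{\operatorname{Ext}}\nc{\ol}{\overline}
\newenvironment{thm}[1]{\label{#1}{\bf Theorem.\ }\em}{\par}
\newenvironment{prop}[1]{\label{#1}{\bf Proposition.\ }\em}{\par}
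\newenvironment{lem}[1]{\label{#1}{\bf Lemma.\ }\em}{\par}
\newenvironment{cor}[1]{\label{#1}{\bf Corollary.\ }\em}{\par}

\begin{document}
\setcounter{section}{-1}

\title{On the Duflo--Serganova functor for Kac--Moody superalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Duflo--Serganova functor attached to an isotropic simple root of a symmetrizable Kac--Moody superalgebra takes every simple highest weight module of non-critical level to a semisimple module, in which no summand occurs together with its parity shift. The same holds for a set of mutually orthogonal isotropic simple roots, with two cases of maximal rank left aside.
\end{abstract}

\maketitle

\section{Introduction}
Kac--Moody superalgebras differ from Kac--Moody algebras mainly by the presence of isotropic real roots. The effect of these roots on the root system is described by Gorelik and Kerbis in~\cite{GK}. This paper is about their effect on representations.

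Let $y$ be an odd element of a Lie superalgebra $\fg$ with $[y,y]=0$, for instance a root vector of an isotropic root. For a $\fg$-module $V$ put
$$\DS_y(V):=\operatorname{Ker}y/\operatorname{Im}y.$$
This is a symmetric monoidal functor to the modules over $\fg_y:=\DS_y(\fg)$. It was introduced by Duflo and Serganova~\cite{DS}, see the survey~\cite{GHSS}. The first question about $\DS_y$ is what it does to simple modules. The functor is neither left nor right exact, so there is no formal reason for the result to be semisimple. For finite-dimensional modules over basic Lie superalgebras it is semisimple, by a case by case computation, see~\ref{earlier}. We show that semisimplicity holds for all simple highest weight modules, also over affine superalgebras away from the critical level.

\subsection{Main result}\label{setting}
Let $\fg$ be an indecomposable symmetrizable Kac--Moody superalgebra having an isotropic root. By~\cite{Hoyt},~\cite{S}, it is of type (Fin) or (Aff). Fix any set of simple roots $\Sigma$, and let $Q=\ZZ\Sigma$. In type (Aff) let $\delta$ be the minimal positive imaginary root; a weight $\lambda$ is {\em non-critical} if $(\lambda+\rho,\delta)\neq0$. In type (Fin) we put $\delta:=0$ and call every weight non-critical.

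Let $S\subset\Sigma$ be a non-empty set of mutually orthogonal isotropic roots, and let
$$y:=\sum_{\beta\in S}e_\beta$$
be the sum of the corresponding Chevalley generators. We call $(\fg,S)$ {\em degenerate} if $r:=|S|\geq2$ and $\fg$ is $A(r-1|r-1)^{(1)}$ or $A(2r-1|2r-1)^{(2)}$.

Fix a non-critical weight $\lambda$. We order $\CC$ by means of an injective $\QQ$-linear map $\CC\to\RR$, chosen so that $(\lambda+\rho,\delta)<0$ in type (Aff). For $\mu\in\lambda+Q$ the number
$$\ell(\mu):=\sum_{\alpha\in\Delta^+:\ (\mu+\rho,\alpha)>0}\dim\fg_\alpha$$
is finite. Let $L(\lambda)$ be the simple module with an even highest weight vector of weight $\lambda$.

\subsubsection{}
\begin{thm}{thmmain}
Assume that $\lambda$ is non-critical and $(\fg,S)$ is not degenerate.
\begin{enumerate}
\item $\DS_y(L(\lambda))$ is a direct sum of simple highest weight $\fg_y$-modules.
\item $\DS_y(L(\lambda))$ is pure: no simple module occurs in it together with its parity shift. More precisely, if the highest weight of a summand is the restriction of $\mu\in\lambda+Q$, where $(\mu,S)=0$, then its highest weight vector has parity $\ell(\lambda)+\ell(\mu)$.
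\end{enumerate}
\end{thm}

No integrality, dominance or integrability of $\lambda$ is assumed. In the next corollary $C(\pi)$ is the cone spanned by the even principal roots, as in~\cite{GK}.

\subsubsection{}
\begin{cor}{cormain}
\begin{enumerate}
\item In the setting of Theorem~\ref{thmmain}, the module $\DS_y(L(\lambda))$ is determined by the supercharacter of $L(\lambda)$. If $(\lambda,S)=0$, the class of the highest weight vector generates a simple direct summand.
\item For non-critical $\lambda$, the module $\DS_y(L(\lambda))$ is semisimple and pure for any non-zero $y\in\fg_\beta$, where $\beta$ is an isotropic root outside $\pm C(\pi)$. In type I this covers all isotropic roots.
\item Let $\fg=\dot\fg^{(1)}$, where $\dot\fg$ is a basic Lie superalgebra not of type $A(n|n)$. Let $y\in\dot\fg_{\ol1}$ be any element with $[y,y]=0$. At every non-critical level, $\DS_y$ takes the simple vacuum module over $\fg$ to a semisimple module over $\dot\fg_y^{(1)}$. The vacuum vector generates the simple vacuum module over $\dot\fg_y^{(1)}$.
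\end{enumerate}
\end{cor}

The critical level, the non-symmetrizable superalgebras and the degenerate pairs are not treated here.

\subsection{Earlier work}\label{earlier}
For finite-dimensional simple modules, semisimplicity and purity were proved by Heidersdorf and Weissauer for $\fgl(m|n)$~\cite{HW}, by Gorelik and Heidersdorf for $\fosp(m|2n)$~\cite{GH}, and by Gorelik for the exceptional superalgebras~\cite{G1}. These papers also give the multiplicities explicitly. Theorem~\ref{thmmain} contains their semisimplicity and purity statements, see~\ref{proofcor}.

For infinite-dimensional modules less is known. The map induced by $\DS_y$ on the Grothendieck group of the category $\mathcal O$ for $\fgl(m|n)$ is studied in~\cite{HPS}, integrable vacuum modules are treated in~\cite{GS}, and unitarizable modules in~\cite{Sch}. We do not know of an earlier semisimplicity theorem for all simple modules of the category $\mathcal O$, even for $\fgl(m|n)$.

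\subsection{Method}
We do not compute $\DS_y(L(\lambda))$. We build it from classes in $\Ext^\bullet(L(\mu),L(\lambda))$, where $\mu$ is moved far away along $S$. For such $\mu$ the module $\DS_y(L(\mu))$ is simple up to any given depth. Enough classes exist because of the following parity property, in which $p:Q\to\ZZ_2$ is the parity function.

\subsubsection{}
\begin{thm}{thmparity}
If $\lambda$ is non-critical and $H_k(\fn^-,L(\lambda))_\mu\neq0$, then
$$k\equiv p(\lambda-\mu)+\ell(\lambda)+\ell(\mu)\pmod 2.$$
\end{thm}

For Lie algebras and for $\fgl(m|n)$, parity vanishing of this kind belongs to Kazhdan--Lusztig theory, see~\cite{CPS},~\cite{BLW}. Our proof has a geometric step and a combinatorial step. The first replaces the flag variety by configuration spaces, following~\cite{SV},~\cite{KV} (see~\cite{BFS} for quantum groups), and uses weights as in~\cite{KL}. The second is a walk along the skeleton. It ends with the description of the totally positive cone given in~\cite{GHS},~\cite{GK}.

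Several other ideas are borrowed. The ordered product in~\ref{slopes} is modelled on~\cite{Dy}, and its inversion is that of~\cite{Re}. The exact functor in~\ref{step2} is Deligne's fibre functor from~\cite{Katz}. The use of $\operatorname{Aut}\CC$ in Lemma~\ref{lemrational} is in the spirit of~\cite{BW}. The passage from parity to direct sum decompositions follows~\cite{CPS},~\cite{JMW}. Parity is also behind the proofs in~\cite{GH},~\cite{G1}.

\subsection{Content of the paper}
Section~\ref{secprelim} fixes notation and introduces matrices $P$ and $R$ which encode the $\fn^-$-homology of simple modules.

In Section~\ref{secconf} we interpret $P$ and $R$ on configuration spaces.

In Section~\ref{secfactors} we factorize $R$.

In Section~\ref{secparity} we prove Theorem~\ref{thmparity}.

In Section~\ref{secDS} we extend $\DS_y$ to complexes and compute it on generic simple modules.

In Section~\ref{secproof} we prove Theorem~\ref{thmmain} and Corollary~\ref{cormain}.

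Section~\ref{secex} contains examples.

\subsection{Index of definitions and notation}
We work over $\CC$, and $\NN=\ZZ_{\geq0}$. Exterior powers are taken in the super sense.
\begin{center}
\begin{tabular}{lcl}
$\kappa(\lambda)$, $c_{\lambda\mu}$ && \ref{shap}\\
$P$, $R$ && \ref{PR}\\
$\slp$, $\Theta^{(s)}$, $\theta_{\lambda\mu}$ && \ref{slopes}\\
$\cI^J_\lambda$, $G$, $\chi$ && \ref{conf}\\
depth, $\fu^\pm$, singular vector && \ref{depth}\\
$\cC$, $\cD$, top class && \ref{complexes}\\
$D$-good weight && \ref{good}
\end{tabular}
\end{center}

\section{Preliminaries}\label{secprelim}
We keep the notation of~\ref{setting}. Write $\fg=\fn^-\oplus\fh\oplus\fn^+$, $\Sigma=\{\alpha_i\}$ and $Q^+=\NN\Sigma$. We write $\mu\leq\lambda$ if $\lambda-\mu\in Q^+$. The Chevalley generators are normalized by $[e_i,f_i]=h_{\alpha_i}$, where $\mu(h_\alpha)=(\mu,\alpha)$, and $2(\rho,\alpha_i)=(\alpha_i,\alpha_i)$. The Verma module is denoted by $M(\lambda)$.

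\subsection{Roots}\label{roots}
We use the following facts from~\cite{GHS},~\cite{GK}. The skeleton $\Sk$ is a connected graph whose vertices $u$ label sets of simple roots $\Sigma_u$. We denote by $Q^+_u$ and $\fn^+_u$ the corresponding semigroup and subalgebra.
\begin{itemize}
\item[(R1)] An edge $u\to u'$ is a reflexion at some $\alpha\in\Sigma_u$. It replaces the positive roots proportional to $\alpha$ by their negatives, and keeps the other positive roots.
\item[(R2)] The positive roots proportional to a positive real root $\alpha$ are $\alpha,2\alpha$ if $\alpha$ is odd and anisotropic, and only $\alpha$ otherwise. They have multiplicity one. For anisotropic $\alpha$ the reflection $s_\alpha$ preserves multiplicities, and $\langle Q,\alpha^\vee\rangle$ lies in $\ZZ$, and in $2\ZZ$ if $\alpha$ is odd.
\item[(R3)] The roots not proportional to real roots lie in $\ZZ\delta$. One has $(\delta,Q)=0$, and $\Delta$ is finite modulo $\delta$.
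\item[(R4)] $\bigcap_{u\in\Sk}Q^+_u=\NN\delta$.
\end{itemize}

\subsection{The Jantzen sum formula}\label{shap}
Put $\kappa(\lambda):=(\lambda+\rho,\lambda+\rho)$. For $\gamma=\lambda-\mu>0$ with $\kappa(\lambda)=\kappa(\mu)$ set
$$c_{\lambda\mu}:=\sum_{n\geq1}(-1)^{(n-1)p(\gamma/n)}\dim\fg_{\gamma/n},$$
where the sum is over those $n$ for which $\gamma/n$ is a root. For all other pairs set $c_{\lambda\mu}:=0$. Kac's formula for the Shapovalov determinant (\cite{K}, see also~\cite{G2}, Section 4) gives, for the Jantzen filtration,
\begin{equation}\label{jantzen}
\sum_{i>0}\ch M(\lambda)^i=\sum_\mu c_{\lambda\mu}\ch M(\mu).
\end{equation}
If $\lambda$ is non-critical, then $\kappa(\lambda)\neq\kappa(\lambda-\gamma)$ for non-zero $\gamma\in\ZZ\delta$. By (R2) and (R3), the non-zero $c_{\lambda\mu}$ are then of two kinds. Either $\gamma$ is a multiple of an anisotropic real root and $c_{\lambda\mu}=1$, or $\gamma=k\beta$ for an isotropic root $\beta$ with $(\lambda+\rho,\beta)=0$, and $c_{\lambda\mu}=(-1)^{k-1}$.

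\subsection{The matrices $P$ and $R$}\label{PR}
Consider matrices $(X_{\lambda\mu})_{\lambda,\mu\in\fh^*}$ over $\ZZ[q^{\pm1}]$ with $X_{\lambda\mu}=0$ unless $\mu\leq\lambda$. They form a ring, with the involution $\ol q=q^{-1}$ acting on the entries. Define
$$P_{\lambda\mu}:=\sum_k(-q)^k\dim H_k(\fn^-,L(\lambda))_\mu,\qquad R:=P^{-1}\ol P.$$
Then $R\ol R=1$ and $\ch L(\lambda)=\sum_\mu P_{\lambda\mu}(1)\ch M(\mu)$. The matrix $P$ is unitriangular, with off-diagonal entries in $q\ZZ[q]$. Hence it is recovered from $R$ by the recursion
\begin{equation}\label{recursion}
\ol{P_{\lambda\mu}}-P_{\lambda\mu}=\sum_{\mu<\nu\leq\lambda}P_{\lambda\nu}R_{\nu\mu}.
\end{equation}
Since $L(\lambda)$ is self-dual, $\dim H^k(\fn^+,L(\lambda))_\mu=\dim H_k(\fn^-,L(\lambda))_\mu$.

\subsection{Slopes}\label{slopes}
Fix an additive map $\zeta:Q\to\RR$ whose values on $\Sigma$ are linearly independent over $\QQ$. For $\gamma>0$ put $\slp(\gamma):=\zeta(\gamma)/\htt\gamma$. Two elements have the same slope only if they are proportional. By induction on the height there is a unique factorization
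$$R=\prod_s\Theta^{(s)},$$
where $s$ decreases from left to right, $\Theta^{(s)}$ is unitriangular, and its non-zero off-diagonal entries have $\slp(\lambda-\mu)=s$. For $\mu<\lambda$ let $\theta_{\lambda\mu}$ be the $(\lambda,\mu)$ entry of $\Theta^{(\slp(\lambda-\mu))}$. Then
\begin{equation}\label{reineke}
\theta_{\lambda\mu}=\sum(-1)^{k-1}R_{\mu_0\mu_1}R_{\mu_1\mu_2}\cdots R_{\mu_{k-1}\mu_k},
\end{equation}
summed over the chains $\lambda=\mu_0>\dots>\mu_k=\mu$ with $\slp(\lambda-\mu_j)>\slp(\lambda-\mu)$ for $0<j<k$.

Indeed, write $R=R_>\Theta^{(s)}R_<$ and $E:=R_>^{-1}$. Let $\Pi$ be the operator which keeps only the off-diagonal entries of slope greater than $s$. Then $\Pi(ER)=0$, so $E=1-\Pi(E(R-1))$. The entries of slope $s$ in $E(R-1)$ are those of $\Theta^{(s)}$. Iterating the equation for $E$ gives~(\ref{reineke}).

\section{Configuration spaces}\label{secconf}

\subsection{The complexes $\cI^J_\lambda$}\label{conf}
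Let $\gamma=\sum k_i\alpha_i\in Q^+$ and $N:=\htt\gamma$. Take a set $J$ with $N$ elements and attach a simple root $\alpha_a$ to each $a\in J$, using $\alpha_i$ exactly $k_i$ times. The group $G:=\prod S_{k_i}$ acts on $\CC^J$ and on $T:=(\CC^*)^J$. Let $\chi$ be the product of the sign characters of the factors $S_{k_i}$ with $\alpha_i$ even. The superscript $\chi$ denotes the isotypic component.

For a small $\epsilon\neq0$ consider
$$\Phi^J_\lambda:=\prod_at_a^{-\epsilon(\lambda,\alpha_a)}\prod_{a<b}(t_a-t_b)^{\epsilon(\alpha_a,\alpha_b)}.$$
The $G$-invariant form $d\log\Phi^J_\lambda$ defines an equivariant local system of rank one on the complement to the hyperplanes $t_a=0$, $t_a=t_b$. Let $\cI^J_\lambda$ be its intersection complex on $\CC^J$, normalized so that the local system sits in degree zero.

The function $\Phi^J_\lambda$ is homogeneous of degree $\frac\epsilon2(\kappa(\lambda-\gamma)-\kappa(\lambda))$. Since dilations contract $\CC^J$ to the origin, $R\Gamma(\CC^J,\cI^J_\lambda)$ is the stalk at $0$ and $R\Gamma_c(\CC^J,\cI^J_\lambda)$ is the costalk at $0$.

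For $J=J'\sqcup J''$ and $\gamma':=\sum_{a\in J'}\alpha_a$ we have, up to a constant,
\begin{equation}\label{factor}
\Phi^J_\lambda=\Phi^{J'}_\lambda\ \Phi^{J''}_{\lambda-\gamma'}\prod_{a\in J',\,b\in J''}(1-t_a/t_b)^{\epsilon(\alpha_a,\alpha_b)}.
\end{equation}
The last factor defines a local system near the stratum $0\times(\CC^*)^{J''}$, which is trivial on this stratum. Therefore, equivariantly for the stabilizer of $J'$,
\begin{equation}\label{restrict}
\cI^J_\lambda|_{0\times(\CC^*)^{J''}}\cong(\cI^{J'}_\lambda)_0\otimes\cI^{J''}_{\lambda-\gamma'}|_{(\CC^*)^{J''}}.
\end{equation}

The next two lemmas hold for the contragredient superalgebra of any symmetric complex matrix.

\subsubsection{}
\begin{lem}{lemstalk}
For all sufficiently small $\epsilon\neq0$ one has
$$\mathcal H^{N-k}(\cI^J_\lambda)_0^\chi\cong H_k(\fn^-,L(\lambda))_{\lambda-\gamma}.$$
\end{lem}
\begin{proof}
Consider the contragredient Lie algebra with the matrix $((\alpha_a,\alpha_b))_{a,b\in J}$, and the highest weight with coordinates $(\lambda,\alpha_a)$. Let $\tilde\fn$ be the free Lie algebra on the $f_a$, and $\tilde M$ the Verma module which is free over $U(\tilde\fn)$. We take the multilinear components, in which each $f_a$ occurs once, and use two known results.

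(a) For a central arrangement with exponents close to zero, the intersection cohomology is computed by the complex of flag forms, that is, by the image of the Shapovalov map from the flag complex to the Aomoto complex. This is compatible with finite symmetry groups (\cite{KV}, Sections 5, 6).

(b) For our arrangement, the flag complex in degree $N-k$ is the multilinear component of the chain complex $\Lambda^k\tilde\fn\otimes\tilde M$, with the action of $G$ twisted by the sign character. Up to non-zero scalars, the Shapovalov map is the contravariant form (\cite{SV}, Sections 5, 6).

So the stalk of $\cI^J_\lambda$ is computed by the multilinear chain complex in which $\tilde\fn$ and $\tilde M$ are divided by the radicals of their forms.

Let $\chi_1$ be the product of the sign characters of the $S_{k_i}$ with $\alpha_i$ odd. The exact functor $X\mapsto(X\otimes\chi_1)^G$ substitutes the generators $f_i$ of $\fg$ for the $f_a$, with the Koszul sign rule. It takes the multilinear components of $\tilde\fn$, $\tilde M$ and of the chain complex to the components of weight $\gamma$ of their analogues for $\fg$.

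This functor also takes radicals to radicals. Indeed, in height $m$ the radical of $\tilde M$ is the common kernel of all products of $m$ operators $e_a$, and the radical of $\tilde\fn$ is the common kernel of all products of $m-1$ operators $\ad e_a$. The functor turns these maps into the corresponding maps built from the $e_i$. It remains to note that $\chi=\operatorname{sgn}\cdot\chi_1$.
\end{proof}

\subsubsection{}
\begin{lem}{lemrational}
Let $\mathbf x$ be the vector with coordinates $(\alpha_i,\alpha_j)$ and $(\lambda,\alpha_i)$. Let $V$ be the smallest subspace defined over $\QQ$ which contains $\mathbf x$. For fixed $\gamma$, the polynomial $P_{\lambda,\lambda-\gamma}$ has the same value at $\mathbf x$ as at all points of a dense Zariski open subset of $V$.
\end{lem}
\begin{proof}
The coefficients of $P_{\lambda,\lambda-\gamma}$ are expressed through ranks of matrices whose entries are polynomials in $\mathbf x$ over $\QQ$. So the generic value on $V$ is attained at any point $\mathbf x'\in V$ which is generic over $\QQ$.

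Neither $\mathbf x$ nor $\mathbf x'$ lies in a proper rational subspace of $V$. By the linear independence of exponential functions, for all but countably many $\epsilon$ both $\exp(\pi i\epsilon\mathbf x)$ and $\exp(\pi i\epsilon\mathbf x')$ are generic points over $\QQ$ of the torus $\exp V$. Hence they are conjugate under an automorphism of $\CC$.

The $\chi$-components of the two local systems are local systems of rank one on an open subset of $\CC^J/G$. Their monodromies are, up to sign, monomials in the coordinates of these two points. So they are conjugate too, and their intersection complexes have stalks of equal dimensions. Now apply Lemma~\ref{lemstalk}.
\end{proof}

\subsection{Weights}\label{weights}
Assume that $\mathbf x$ and $\epsilon$ are rational. Our local systems then have finite monodromy. So all complexes below are direct summands of complexified complexes of mixed Hodge modules~\cite{Sa}, and $\cI^J_\lambda$ is pure of weight zero. For a complex $K$ of this kind on a point, with an action of $G$, put
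$$\langle K\rangle:=(-q)^N\sum_{i,m}(-1)^iq^{-m}\dim\bigl(\operatorname{Gr}^W_mH^i(K)\bigr)^\chi.$$
This is additive in distinguished triangles. It is multiplicative for complexes induced from tensor products attached to a decomposition $J=J'\sqcup J''$.

\subsubsection{}
\begin{lem}{lemR}
For small $\epsilon$ one has $R_{\lambda,\lambda-\gamma}=\langle R\Gamma_c(T,\cI^J_\lambda)\rangle$. This is zero if $\kappa(\lambda)\neq\kappa(\lambda-\gamma)$.
\end{lem}
\begin{proof}
Taking a stalk does not increase weights, and $R\Gamma$ does not decrease them. So $\mathcal H^i(\cI^J_\lambda)_0$ is pure of weight $i$, and Lemma~\ref{lemstalk} gives $\langle(\cI^J_\lambda)_0\rangle=P_{\lambda,\lambda-\gamma}$.

Verdier duality exchanges stalks with costalks and replaces $\epsilon$ by $-\epsilon$. Hence $\langle R\Gamma_c(\CC^J,\cI^J_\lambda)\rangle=\ol{P_{\lambda,\lambda-\gamma}}$. Stratify $\CC^J$ by the set $J'$ of vanishing coordinates. By~(\ref{restrict}),
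$$\ol{P_{\lambda,\lambda-\gamma}}=\sum_{0\leq\gamma'\leq\gamma}P_{\lambda,\lambda-\gamma'}\,\langle R\Gamma_c((\CC^*)^{J''},\cI^{J''}_{\lambda-\gamma'})\rangle.$$
Comparison with $\ol P=PR$ gives the formula by induction on $N$. If $\kappa(\lambda)\neq\kappa(\lambda-\gamma)$, the monodromy along the orbits of dilations is non-trivial, so $R\Gamma_c(T,\cI^J_\lambda)=0$.
\end{proof}

\section{The factors of $R$}\label{secfactors}

\subsection{}
\begin{prop}{proptheta}
For non-critical $\lambda$ and $\mu<\lambda$ one has
$$\theta_{\lambda\mu}=c_{\lambda\mu}(q-q^{-1})q^{w_{\lambda\mu}}.$$
For $c_{\lambda\mu}\neq0$ the integer $w_{\lambda\mu}$ is given by
\begin{equation}\label{w}
c_{\lambda\mu}w_{\lambda\mu}=\sum_{\mu<\nu<\lambda}\pm\, c_{\lambda\nu}c_{\nu\mu},
\end{equation}
with the minus sign exactly when $\slp(\lambda-\nu)>\slp(\nu-\mu)$.
\end{prop}

\subsection{Proof}
Put $\gamma:=\lambda-\mu$. We first prove that the formula for $\theta_{\lambda\mu}$ holds with some integer $w_{\lambda\mu}$.

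\subsubsection{Reductions}
The entry $\theta_{\lambda\mu}$ depends on finitely many entries of $P$. By Lemma~\ref{lemrational} we can replace $\mathbf x$ by a sufficiently general rational point of $V$. This keeps $\lambda$ non-critical, and does not change which of the numbers $\kappa(\nu)$, $\mu\leq\nu\leq\lambda$, are equal. It does not change the root system either. Indeed, the Cartan matrix is proportional to a rational one, except in the families $D(2|1;a)$ and $D(2|1;a)^{(1)}$, where only $a$ is changed. So we assume that $\mathbf x$ is rational.

If $\kappa(\lambda)\neq\kappa(\mu)$, then $\theta_{\lambda\mu}=0$ by~(\ref{reineke}) and Lemma~\ref{lemR}. Let $\kappa(\lambda)=\kappa(\mu)$. Then $\gamma\notin\ZZ\delta$, and $\cI^J_\lambda|_T$ is the pull-back of a complex $\cF$ on $\ol T:=T/\CC^*$.

\subsubsection{A toric variety}
Choose an additive map $\xi:Q\to\ZZ$ such that $\xi(\gamma')$ has the sign of $\slp(\gamma')-\slp(\gamma)$ for all $0<\gamma'\leq\gamma$. In particular $\xi(\gamma)=0$. So
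$$f:=\prod_at_a^{\xi(\alpha_a)}$$
is a $G$-invariant character of $\ol T$, and $\xi$ can be viewed as a linear form on the cocharacter space $\RR^J/\RR$.

This space carries the braid fan. Its cones $\sigma$ correspond to the ordered partitions $J=J_1\sqcup\dots\sqcup J_k$, and $\sigma$ is spanned by the indicator vectors of the sets $J_1\cup\dots\cup J_j$ with $j<k$. Intersect the braid fan with the half-space $\xi\geq0$ and take a $G$-invariant regular refinement, see~\cite{CHS}. Let $\cY\supset\ol T$ be the resulting smooth toric variety. Then $f$ extends to a proper map $\cY\to\CC$.

Extend $\cF$ by zero to $f^{-1}(\CC^*)$, and then by the derived direct image to $\cY$. Denote the result by $\cE$, and put
$$\Psi_\lambda:=R\Gamma_c(\cY,\cE).$$

\subsubsection{}\label{step1}
We claim that
\begin{equation}\label{thetaPsi}
\theta_{\lambda\mu}=(q^{-2}-1)\langle\Psi_\lambda\rangle.
\end{equation}
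Call a cone of either fan {\em positive} if $\xi>0$ on all its rays; the zero cone is positive. For $\sigma=(J_1,\dots,J_k)$ put $\mu_j:=\lambda-\sum_{a\in J_1\cup\dots\cup J_j}\alpha_a$. Let $\cF_\sigma$ be the complex on $\ol T$ whose pull-back to $T$ is the exterior product of the $\cI^{J_j}_{\mu_{j-1}}$.

Let $\tau$ be a cone of $\cY$ whose relative interior lies in that of $\sigma$, and let $O_\tau$ be its orbit. For $a\in J_i$, $b\in J_j$ and $i<j$, the function $t_a/t_b$ is regular near $O_\tau$ and vanishes on $O_\tau$. By~(\ref{factor}), we can replace $\cF$ by $\cF_\sigma$ when computing $\cE|_{O_\tau}$.

The complex $\cF_\sigma$ is monodromic for the dilations of the separate blocks $J_j$. So in the chart $\CC^d\times O_\tau$, where $d=\dim\tau$, it is the exterior product of $d$ local systems $\mathcal K$ of rank one on $\CC^*$ and a complex on $O_\tau$. For a ray with $\xi=0$ we extend $\mathcal K$ by zero, and the stalk at the origin vanishes. For a ray with $\xi>0$ the stalk is $R\Gamma(\CC^*,\mathcal K)$, whose weight polynomial is opposite to that of $R\Gamma_c(\CC^*,\mathcal K)$.

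The stabilizer of $\tau$ in $G$ equals the stabilizer of $\sigma$. It commutes with the dilations of the blocks, so it acts trivially on the cohomology of their orbits. Therefore $O_\tau$ contributes to $\langle\Psi_\lambda\rangle$ the same as $(-1)^{\dim\tau}R\Gamma_c(\ol T,\cF_\sigma)$ if $\tau$ is positive, and contributes nothing otherwise.

Let $g(\sigma)$ be the sum of $(-1)^{\dim\tau}$ over the positive $\tau$ whose relative interior lies in that of $\sigma$. Consider the sum of $g$ over all faces of $\sigma$. It equals $1$ if $\xi\leq0$ on $\sigma$. Otherwise it equals $0$, because the simplicial complex of non-zero positive cones in $\sigma$ is a deformation retract of the contractible set $(\sigma\cap\{\xi>0\})/\RR_{>0}$. The function equal to $(-1)^{\dim\sigma}$ on positive $\sigma$ and to $0$ on the other cones has the same sums over faces. Hence it coincides with $g$.

The $G$-orbits of positive cones $\sigma$ are exactly the chains in~(\ref{reineke}), and $\dim\sigma=k-1$. By Lemma~\ref{lemR}, the term $R\Gamma_c(\ol T,\cF_\sigma)$, multiplied by the weight polynomial $q^{-2}-1$ of $\CC^*$, gives $R_{\mu_0\mu_1}\cdots R_{\mu_{k-1}\mu_k}$. This proves~(\ref{thetaPsi}).

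\subsubsection{}\label{step2}
Let $j:\CC^*\to\CC$ be the inclusion. Since $f$ is proper on $\cY$,
$$\Psi_\lambda^\chi=R\Gamma_c(\CC,Rj_*K),\qquad K:=(Rf_!\cF)^\chi.$$
For a perverse sheaf $K'$ on $\CC^*$, the complex $R\Gamma_c(\CC,Rj_*K')$ lies in degrees $\geq0$ by Artin's vanishing theorem. It also lies in degrees $\leq0$, since it is the cohomology of the affine curve $\mathbb P^1\setminus\{0\}$ with coefficients in the extension of $K'$ by zero. So its dimension is the Euler characteristic of $K'$ on $\CC^*$. Consequently, the Betti numbers of $\Psi^\chi_\lambda$ do not change when $K$ is tensored with a local system of rank one.

Take $\omega\in\fh^*$ with $(\omega,\alpha_i)=\xi(\alpha_i)$, and put $\lambda':=\lambda+s\omega$ with $s\in\QQ$. Then $\Phi^J_{\lambda'}=\Phi^J_\lambda f^{-\epsilon s}$, so $\Psi^\chi_\lambda$ and $\Psi^\chi_{\lambda'}$ have the same Betti numbers. For $s$ outside a finite set which does not depend on $\epsilon$, the following hold:
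\begin{itemize}
\item[(a)] $\kappa(\lambda')\neq\kappa(\lambda'-\gamma')$ whenever $0<\gamma'\leq\gamma$ is not proportional to $\gamma$;
\item[(b)] $\Phi^J_{\lambda'}$ has non-zero order along every divisor of $\cY$ with $\xi>0$.
\end{itemize}
Fix such an $s$, and then take $\epsilon$ small. By (b) the monodromy around these divisors is non-trivial. So $\Psi_{\lambda'}=R\Gamma_c(\ol T,\cF')$, where $\cF'$ is the complex $\cF$ for $\lambda'$. Put $\nu_0:=\lambda'-\gamma$, and note that $c_{\lambda'\nu_0}=c_{\lambda\mu}$.

\subsubsection{}\label{step3}
We compute $R\Gamma_c(\ol T,\cF')^\chi$. For $\nu_0\leq\nu\leq\lambda'$ let $J_\nu$ and $G_\nu$ be the set and the group attached to $\nu-\nu_0$. Embed $\CC^{J_\nu}/G_\nu$ into $\CC^J/G$ by adding points at the origin.

The $\chi$-component of the direct image of $\cI^{J_\nu}_\nu[|J_\nu|]$ is a simple perverse sheaf $\sL_\nu$ on $\CC^J/G$, and the $\sL_\nu$ have distinct supports. Let $\sM_\nu$ be the extension by zero of the restriction of $\sL_\nu$ to $(\CC^*)^{J_\nu}/G_\nu$. It is perverse, since this open embedding is affine, and it surjects onto $\sL_\nu$.

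By~(\ref{restrict}) and Lemma~\ref{lemstalk}, we have $[\sL_\nu]=\sum_{\nu'}P_{\nu\nu'}(1)[\sM_{\nu'}]$ in the Grothendieck group. The characters of simple and Verma modules satisfy the same relation. Hence
$$[\sM_\nu:\sL_{\nu'}]=[M(\nu):L(\nu')]\qquad\text{for }\nu_0\leq\nu'\leq\nu\leq\lambda'.$$
We find these multiplicities from (a) and~(\ref{jantzen}), looking only at weights $\geq\nu_0$.

Suppose $c_{\lambda\mu}=0$. Then $c_{\lambda'\nu}=0$ for all $\nu\geq\nu_0$. Indeed, if $(\gamma,\gamma)\neq0$, no other positive multiple $\gamma'$ of $\gamma$ has $\kappa(\lambda'-\gamma')=\kappa(\lambda')$. If $(\gamma,\gamma)=0$, no root is proportional to $\gamma$. So $\sM_{\lambda'}=\sL_{\lambda'}$. Its stalk at $0$ vanishes, hence so does its costalk, and $R\Gamma_c(T,\cI^J_{\lambda'})^\chi=0$.

Suppose $c_{\lambda\mu}\neq0$. If $\gamma$ is a multiple of an anisotropic root, put $k:=1$ and $\nu_1:=\lambda'$. If $\gamma=k\beta$ with $\beta$ isotropic, put $\nu_j:=\nu_0+j\beta$. In both cases $c_{\lambda\mu}=(-1)^{k-1}$. By induction on $j$, the right-hand side of~(\ref{jantzen}) for $M(\nu_j)$ equals $\ch L(\nu_{j-1})$ in weights $\geq\nu_0$. This gives exact sequences
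$$0\to\sL_{\nu_{j-1}}\to\sM_{\nu_j}\to\sL_{\nu_j}\to0,\qquad 1\leq j\leq k.$$
Here $\sL_{\nu_0}$ is the skyscraper at $0$, and $\sM_{\nu_j}$ has zero stalk at $0$. So the stalk of $\sL_{\nu_j}$ at $0$ is one-dimensional and sits in degree $-j$. By duality $R\Gamma_c(\sL_{\nu_j})$ is one-dimensional and sits in degree $j$. Hence $R\Gamma_c(\sM_{\lambda'})$ is two-dimensional, in degrees $k-1$ and $k$.

The invariant class $d\log\prod t_a$ gives, by the Leray--Hirsch theorem,
$$H_c^\bullet(T,\cI^J_{\lambda'})^\chi\cong H^\bullet_c(\CC^*)\otimes H^\bullet_c(\ol T,\cF')^\chi.$$
Therefore $\Psi^\chi_{\lambda'}$, and with it $\Psi^\chi_\lambda$, is zero in the first case. In the second case it is one-dimensional and sits in degree $N+k-2$. The weight polynomial of a one-dimensional space is a monomial. So~(\ref{thetaPsi}) gives $\theta_{\lambda\mu}=c_{\lambda\mu}(q-q^{-1})q^w$ for some integer $w$.

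\subsubsection{}
It remains to prove~(\ref{w}). Put $q=e^\hbar$ and $C:=(c_{\lambda\mu})$, and consider only the rows indexed by non-critical weights. By the above,
$$\theta_{\lambda\mu}=2\hbar c_{\lambda\mu}+2\hbar^2c_{\lambda\mu}w_{\lambda\mu}+O(\hbar^3),\qquad R=1+2\hbar C+\hbar^2R_2+O(\hbar^3).$$
The identity $R\ol R=1$ gives $R_2=2C^2$. The factorization of $R$ gives
$$(R_2)_{\lambda\mu}=2c_{\lambda\mu}w_{\lambda\mu}+4\sum_{\nu:\ \slp(\lambda-\nu)>\slp(\nu-\mu)}c_{\lambda\nu}c_{\nu\mu}.$$
Comparing the two expressions we obtain~(\ref{w}).\qed

\section{Parity of the homology}\label{secparity}
Fix a non-critical $\lambda$ and an order on $\CC$ as in~\ref{setting}. The matrices in~\ref{defect} and Lemma~\ref{lemdefect} have entries in $\ZZ_2$.

\subsection{}\label{defect}
Put $\Omega:=\{a\in\lambda+\rho+Q\mid(a,a)=\kappa(\lambda)\}$. For $u\in\Sk$ and $a,b\in\Omega$ set
$$C_u(a,b):=\sum_{n\geq1}\dim(\fn^+_u)_{(a-b)/n},\qquad l_u(a):=p(\lambda+\rho-a)+\sum_{\alpha:\ (a,\alpha)>0}\dim(\fn^+_u)_\alpha.$$
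The last sum is finite by (R1) and (R3). We view $l_u$ as a diagonal matrix and put
$$E_u:=C_u^2+C_u+l_uC_u+C_ul_u.$$

\subsubsection{}
\begin{lem}{lemdefect}
One has $E_u=0$ for all $u\in\Sk$.
\end{lem}
\begin{proof}
We show that $E_u=E_{u'}$ for every edge $u\to u'$. Let $\alpha\in\Sigma_u$ be the root of this edge. Let $\fu$ be the span of the root spaces in $\fn^+_u$ whose roots are not proportional to $\alpha$. By (R1),
$$C_u=C_\alpha+C',\qquad C_{u'}=C_{-\alpha}+C',$$
where $C'$ is the contribution of $\fu$. For $\eta\in Q$, only finitely many roots of $\fu$ have a positive multiple in $\eta+\ZZ\alpha$. So all sums below are finite.

{\em Entries with $a-b=n\alpha$.} We check that $E_u(a,b)=0$; the same argument applies to $u'$. We can assume $n>0$. Let $l'(a)$ be the contribution of $\fu$ to $l_u(a)$.

Let $\alpha$ be anisotropic. Then $b=s_\alpha a$, no point of $\Omega$ lies between $a$ and $b$, and $l'(a)=l'(b)$. If $\alpha$ is even, then $C_u(a,b)=1$, and the root $\alpha$ is counted in exactly one of $l_u(a)$, $l_u(b)$. If $\alpha$ is odd, then $C_u(a,b)=n$. The roots $\alpha$ and $2\alpha$ together contribute nothing, so $l_u(a)+l_u(b)=p(n\alpha)=n$. In both cases $E_u(a,b)=0$.

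Let $\alpha$ be isotropic. Then $(a,\alpha)=0$. The span of the root spaces $\fu_{\alpha'}$ with $(a,\alpha')>0$ is a finite-dimensional module over the copy of $\fsl(1|1)$ attached to $\alpha$. Its eigenspaces for $h_\alpha$ with non-zero eigenvalue have even dimension. So only the roots orthogonal to $\alpha$ contribute to $l'(a)$, and
\begin{equation}\label{lshift}
l'(a)=l'(a-n\alpha)\quad\text{if }(a,\alpha)=0.
\end{equation}
Now $C_u^2(a,b)=n-1$, $C_u(a,b)=1$ and $l_u(a)+l_u(b)=n$. Again $E_u(a,b)=0$.

{\em Entries with $a-b\notin\ZZ\alpha$.} On these entries
$$E_u+E_{u'}=ZC'+C'Z,\qquad Z:=C_\alpha+C_{-\alpha}+l_u+l_{u'}.$$

If $\alpha$ is even, then $Z=1+s_\alpha$ when $\langle\Omega,\alpha^\vee\rangle\subset\ZZ$, and $Z=1$ otherwise. If $\alpha$ is odd and anisotropic, then $Z=s_\alpha$ when $\langle\Omega,\alpha^\vee\rangle\subset1+2\ZZ$, and $Z=0$ otherwise. Here $s_\alpha$ stands for the permutation matrix. It commutes with $C'$ by (R2).

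If $\alpha$ is isotropic, then $Z=1+Z'$, where $Z'(a,b)=1$ if $(a,\alpha)=0$ and $a-b\in\ZZ\alpha$, and $Z'(a,b)=0$ otherwise. Put
$$m:=\sum_{n\geq1}\ \sum_{\alpha':\ n\alpha'\in a-b+\ZZ\alpha}\dim\fu_{\alpha'}.$$
Then $(Z'C')(a,b)$ equals $m$ if $(a,\alpha)=0$, and $0$ otherwise. Likewise $(C'Z')(a,b)$ equals $m$ if $(b,\alpha)=0$, and $0$ otherwise. These can differ only if $(a-b,\alpha)\neq0$. In that case each inner sum in $m$ is the dimension of an $\fsl(1|1)$-module on which $h_\alpha$ acts by a non-zero scalar, so $m$ is even. Hence $Z$ commutes with $C'$.

Thus $E:=E_u$ does not depend on $u$. If $E(a,b)\neq0$, then $a-b$ is a non-zero element of $Q^+_u$ for every $u$. By (R4), $\fg$ is of type (Aff) and $a-b\in\ZZ_{>0}\delta$. Then $(a,a)=(b,b)$ forces $(\lambda+\rho,\delta)=0$, a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thmparity}}
Put $l(\mu):=p(\lambda-\mu)+\ell(\mu)$. Consider the weights $\mu,\nu\in\lambda+Q$ with $\kappa(\mu)=\kappa(\nu)=\kappa(\lambda)$. If $u$ is the vertex of $\Sigma$, then modulo $2$ we have $c_{\mu\nu}=C_u(\mu+\rho,\nu+\rho)$ and $l(\mu)=l_u(\mu+\rho)$. By~(\ref{w}) and Lemma~\ref{lemdefect},
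$$w_{\mu\nu}+1\equiv l(\mu)+l(\nu)\pmod2\qquad\text{whenever }c_{\mu\nu}\neq0.$$
So $\theta_{\mu\nu}(-q)=(-1)^{l(\mu)+l(\nu)}\theta_{\mu\nu}(q)$. This property passes to $R$, and then to $P$ by~(\ref{recursion}).\qed

\section{The functor $\DS_y$}\label{secDS}
From now on $(\fg,S)$ is not degenerate, and $\lambda$ is a fixed non-critical weight.

\subsection{Depth}\label{depth}
The {\em depth} of $\mu\in\lambda+Q$ is the sum of the coefficients in $\lambda-\mu$ of the roots from $\Sigma\setminus S$. Let $\fu^\pm\subset\fn^\pm$ be the span of the root spaces whose roots lie outside $\ZZ S$. Then
$$\fn^+=\fu^+\oplus\bigoplus_{\beta\in S}\CC e_\beta,$$
and the $e_\beta$ span an abelian subalgebra. A highest weight module is finite-dimensional in each depth.

Since $[y,f_\beta]=h_\beta$, only the weights orthogonal to $S$ contribute to $\DS_y$. We have $\fg_y=\fu^-_y\oplus\fh_y\oplus\fu^+_y$, where $\fu_y^\pm:=\DS_y(\fu^\pm)$ and $\fh_y$ is the quotient of $\bigcap_{\beta\in S}\operatorname{Ker}\beta$ by the span of the $h_\beta$. A vector in a $\fg_y$-module is {\em singular} if it is killed by $\fu^+_y$.

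\subsubsection{}
\begin{lem}{lemh}
There is $h\in\fh$, integral on $Q$, with $\delta(h)=0$ and $\beta(h)=1$ for $\beta\in S$, such that
\begin{enumerate}
\item a root orthogonal to $S$ either vanishes on $h$ or lies in $\pm S+\ZZ\delta$;
\item $\fg_y$ is concentrated in degree zero for the grading given by $\ad h$.
\end{enumerate}
\end{lem}
\begin{proof}
We use the lists of roots in~\cite{Ksuper},~\cite{vdL}; recall that $G(3)^{(2)}\cong G(3)^{(1)}$ by~\cite{GK}. In type (Aff) the root $\delta$ has full support and $S\neq\Sigma$. So $S$ is linearly independent modulo $\delta$.

(i) For the non-exceptional series, every root is congruent modulo $\delta$ to a sum of at most two of the vectors $\pm\varepsilon_i$, $\pm\delta_j$. Here the $\varepsilon_i$, $\delta_j$ form an orthogonal basis with $(\varepsilon_i,\varepsilon_i)=-(\delta_j,\delta_j)$. After renumbering and changing signs, $S=\{\beta_1,\dots,\beta_r\}$ with $\beta_i\equiv\varepsilon_i-\delta_i$. A root orthogonal to $S$ either is congruent to some $\pm\beta_i$, or does not involve $\varepsilon_i,\delta_i$ with $i\leq r$. Let $h$ be the sum of the coefficients of $\varepsilon_1,\dots,\varepsilon_r$.

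For $D(2|1;a)$, $G(3)$, $F(4)$ and their affinizations we have $S=\{\beta\}$. Modulo $\delta$, the non-zero roots orthogonal to $\beta$ are $\pm\beta$ and a subsystem of type $\emptyset$, $A_1$, $A_2$ respectively. This subsystem is orthogonal to an $\fsl_2$-factor of the even part of the finite-dimensional superalgebra. Take for $h$ the coroot of this factor, with a suitable sign.

(ii) By (i), the centralizer of the $h_\beta$ is a complex in degrees $-1,0,1$ with the differential $\ad y$. The invariant form makes this complex self-dual. So it suffices to show that $\ad y$ is injective in degree $-1$. This means that, for each $n$ and non-zero $f_i'\in\fg_{-\beta_i+n\delta}$, the elements $z_i:=[e_{\beta_i},f'_i]$ are linearly independent. For $n=0$ they are multiples of the $h_{\beta_i}$.

In the untwisted case and for $n\neq0$, the $z_i$ are multiples of $\dot h_{\beta_i}\otimes t^n$, where $\dot h_{\beta_i}$ lies in the simple finite-dimensional superalgebra. They are independent unless this superalgebra is $\mathfrak{psl}(r|r)$.

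In the twisted case fix $i$. Let $V_1$ and $V_0$ be the spans of the root spaces with roots congruent to $\varepsilon_i+\eta$ and to $\delta_i+\eta$ respectively, where $\eta\in\{0,\pm\varepsilon_k,\pm\delta_k\mid k>r\}$. The space $V:=V_0\oplus V_1$ is non-zero unless $\fg=A(2r-1|2r-1)^{(2)}$. Each of $e_{\beta_i}$, $f_i'$ lies in a copy of $\fsl(1|1)$ whose centre acts on $V$ by a non-zero scalar. Hence $e_{\beta_i}:V_0\to V_1$ and $f'_i:V_1\to V_0$ are bijective, and $z_i$ acts non-trivially on $V$. For $j\neq i$ both $e_{\beta_j}$ and $f_j'$ kill $V$, and so does $z_j$. The independence follows.
\end{proof}

\subsection{Complexes}\label{complexes}
Let $\cC$ be the category of $\fh$-diagonalizable $\fg$-modules with weights in $\lambda+Q$, in which a vector of weight $\mu$ has parity $p(\lambda-\mu)$. Let $\cD$ be the full triangulated subcategory of $D^b(\cC)$ formed by the complexes whose cohomology vanishes in negative depth and is finite-dimensional in each depth.

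For a bounded complex $X$ let $\DS_y(X)$ be the cohomology of $\bigoplus X^i$ for the differential which equals $\partial_X+(-1)^iy$ on $X^i$. A vector in $X^i_\mu$ is given the parity $i+p(\lambda-\mu)$ and the {\em degree} $i+(\mu-\lambda)(h)$. Then $\DS_y(X)$ is a $\fg_y$-module, graded by the degree and by the weights modulo $\ZZ S$. The word {\em homogeneous} refers to these two gradings.

A bounded acyclic complex is an iterated extension of cones of identity maps, so $\DS_y$ kills it. Hence $\DS_y$ is defined on $\cD$ and takes distinguished triangles to long exact sequences.

If $(\mu,S)=0$, the highest weight vector defines a class in $\DS_y(M(\mu))$ and in $\DS_y(L(\mu))$. We call it the {\em top class}. It spans the part of $\DS_y(L(\mu))$ of minimal depth.

\subsubsection{Duality}\label{duality}
The anti-involution $e_i\leftrightarrow f_i$ defines a duality $X\mapsto X^\vee$ on $\cD$, which fixes the simple modules. Put $x:=\sum_{\beta\in S}f_\beta$. In each depth, $\DS_x(X^\vee)$ is dual to $\DS_y(X)$, and the action of $\fu_x^\pm$ is adjoint to that of $\fu_y^\mp$.

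Let $\Sigma'$ be obtained from $\Sigma$ by the reflexions at all roots of $S$. Then $x$ is the element $y$ for the pair $(\Sigma',-S)$. This pair has the same $\fu^\pm$ and the same depth, and $h$ is replaced by $-h$. The simple highest weight modules for $\Sigma$ and for $\Sigma'$ are the same, and a highest weight orthogonal to $S$ does not change. So everything proved for $y$ also applies to $x$.

\subsubsection{The stable complex}\label{stable}
Let $Y\in\cD$. The part of $Y$ of negative depth is an acyclic subcomplex of modules over $\fh+\fn^+$. Dividing by it changes neither $\DS_y(Y)$ nor $H^\bullet(\fn^+,Y)$. Having done so, put
$$\widehat C(Y):=\Lambda(\fu^+)^*\otimes Y,$$
where the dual is the restricted one. The differential is the sum of $\partial_Y$, the Chevalley--Eilenberg differential of $\fu^+$, and the action of $y$, with the usual signs. The degree is defined as above, with the exterior degree added.

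The cochain complex of $\fn^+$ is $\CC[u_\beta\mid\beta\in S]\otimes\Lambda(\fu^+)^*\otimes Y$, where $u_\beta$ is dual to $e_\beta$. Setting all $u_\beta=1$ identifies its component of weight $\mu$ with the subcomplex of $\widehat C(Y)$ spanned by the weights $\mu+\NN S$. An $n$-cochain acquires the degree $n+(\mu-\lambda)(h)$.

Consequently, a homogeneous class in $H(\widehat C(Y))$ of weight $\mu+\ZZ S$ comes from $H^\bullet(\fn^+,Y)_{\mu-\sum k_\beta\beta}$ as soon as all $k_\beta$ are large.

\subsubsection{}
\begin{lem}{lemlift}
Let $Y\in\cD$ be such that $\DS_y(Y)$ vanishes in depth $<d$. Let $v\in\DS_y(Y)$ be a non-zero homogeneous vector of depth $d$ and weight $\mu+\ZZ S$. If all $k_\beta$ are large, then for some $n$ there is a morphism
$$M(\mu-\textstyle\sum k_\beta\beta)[-n]\to Y$$
which sends the top class to $v$.
\end{lem}
\begin{proof}
Consider the projection of $\widehat C(Y)$ to exterior degree zero. In depth $d$, its kernel has a finite filtration by the depth of the factor $Y$. Each quotient is the tensor product of a complex with the part of $(Y,\partial_Y\pm y)$ of some depth $d'<d$. These quotients are acyclic. So the map $H(\widehat C(Y))\to\DS_y(Y)$ is bijective in depth $d$.

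By~\ref{stable}, the vector $v$ is the image of a class in
$$H^n(\fn^+,Y)_{\mu'}=\Hom_\cD(M(\mu'),Y[n]),\qquad\mu':=\mu-\textstyle\sum k_\beta\beta.$$
The map $H^n(\fn^+,Y)_{\mu'}\to\DS_y(Y)$ is natural in $Y$. For $Y=M(\mu')$ it takes the identity morphism to the top class. So, up to sign, it takes any morphism to the image of the top class.
\end{proof}

\subsection{Generic weights}\label{good}
Let $\mu\in\fh^*$ be orthogonal to $S$, and let $D\geq0$. Consider the part of $\DS_y(L(\mu))$ whose depth, counted from $\mu$, is at most $D$. We call $\mu$ {\em $D$-good} if this part is generated by the top class under $\fu_y^-$, and contains no singular vectors other than the multiples of the top class. By~\ref{duality}, the notion is the same for $x$ and for $y$.

\subsubsection{}
\begin{prop}{propgood}
Let $\mu$ be non-critical and orthogonal to $S$. For every $D$, the set of $\tau\in\CC S$ such that $\mu+\tau$ is $D$-good contains a dense Zariski open subset.
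\end{prop}
\begin{proof}
Up to depth $D$, the module $L(\mu+\tau)$ is the quotient of a fixed finite-dimensional space by the kernel of a matrix which is polynomial in $\tau$. The elements of $\fg$ also act by matrices polynomial in $\tau$. So the set in question is constructible. It suffices to show that it contains the complement of a countable union of hyperplanes.

Thus we can assume, writing $\mu$ for $\mu+\tau$, that $\kappa(\nu)\neq\kappa(\nu-\gamma)$ for all $\nu\in\mu+Q$ and all $\gamma\in Q$ not orthogonal to $S$. We count depth and degree from $\mu$.

{\em Step 1.} Let $\Lambda$ be the set of weights in $\mu+Q$ orthogonal to $S$. Take $\nu\in\Lambda$ with $c_{\nu,\nu-\gamma}\neq0$. Then $\gamma$ is orthogonal to $S$, so $\nu-\gamma\in\Lambda$. For $\beta\in S$ and $n\delta\neq0$ we have $(\nu+\rho,\pm\beta+n\delta)\neq0$. So, by Lemma~\ref{lemh} (i), either $\gamma\in\NN\beta$ for some $\beta\in S$, or $\gamma(h)=0$.

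We restrict all matrices to $\Lambda$. Let $T_\beta$ be the matrix with entries $1$ at the places $(\nu,\nu-\beta)$. The numbers $c_{\nu\nu'}$ do not change when both weights are shifted by $\beta\in S$. By Proposition~\ref{proptheta}, all $\Theta^{(s)}$ therefore commute with $T_\beta$. Formula~(\ref{w}) gives $w_{\nu,\nu-k\beta}=1-k$, so the factor of slope $\slp(\beta)$ is $(1+qT_\beta)(1+q^{-1}T_\beta)^{-1}$. Hence
$$R=R'\prod_{\beta\in S}\frac{1+qT_\beta}{1+q^{-1}T_\beta},$$
where $R'_{\nu\nu'}=0$ unless $(\nu-\nu')(h)=0$.

The matrix $P':=P\prod_\beta(1+qT_\beta)$ is unitriangular with off-diagonal entries in $q\ZZ[q]$, and $\ol{P'}=P'R'$. By the recursion~(\ref{recursion}) for this equation, $P'_{\nu\nu'}=0$ unless $(\nu-\nu')(h)=0$. Since $P=P'\prod_\beta(1+qT_\beta)^{-1}$, we conclude that
$$H^n(\fn^+,L(\mu))_{\mu-\eta}\neq0,\quad\eta\notin\ZZ S\qquad\Longrightarrow\qquad n>\eta(h).$$
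By~\ref{stable}, in positive depth $H(\widehat C(L(\mu)))$ lies in positive degrees.

{\em Step 2.} Write $V:=\DS_y(L(\mu))=\bigoplus V^j$, where $j$ is the degree. By Lemma~\ref{lemh} (ii), each $V^j$ is a $\fg_y$-module. Filter $\widehat C(L(\mu))$ by the exterior degree. Since $\DS_y$ commutes with tensor products, duals and exterior powers, we get in each depth a spectral sequence
$$E_2^{i,j}=H^i(\fu^+_y,V^j)\ \Longrightarrow\ H^{i+j}(\widehat C(L(\mu))),\qquad \partial_s:E_s^{i,j}\to E_s^{i+s,j-s+1}.$$

We show by induction on $d>0$ that in depth $d$ the spaces $V^j$ with $j<0$ vanish, and $V^0$ has no non-zero singular vectors. In depth zero $V$ is spanned by the top class, which has degree zero. Let $v\in V^j$ be a singular vector of depth $d$, with $j\leq0$. For $s\geq2$ the target of $\partial_s$ involves only vectors of $V$ of negative degree and of depth less than $d$. So $v$ survives, and $v=0$ by Step 1. For $j<0$, every vector of depth $d$ in $V^j$ is singular by the induction hypothesis. This completes the induction.

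Apply the same to $x$. We find that $(\nu-\mu)(h)\leq0$ for the weights $\nu$ contributing to $\DS_x(L(\mu))$, and that the part with $(\nu-\mu)(h)=0$ has no singular vectors below the top. By~\ref{duality}, this means that $V^j=0$ for $j>0$, and that $V^0$ is generated by the top class. So $\mu$ is $D$-good for every $D$.
\end{proof}

\section{Proof of Theorem~\ref{thmmain}}\label{secproof}

\subsection{}
\begin{lem}{lemext}
For $\mu\in\lambda+Q$ and every $n$, the natural map
$$\Ext^n_\cC(L(\mu),L(\lambda))\to\Ext^n_\cC(M(\mu),L(\lambda))=H^n(\fn^+,L(\lambda))_\mu$$
is surjective.
\end{lem}
\begin{proof}
The left-hand side is computed by the relative Chevalley--Eilenberg complex
$$\Hom_\fh\bigl(\Lambda\fn^+\otimes\Lambda\fn^-\otimes L(\mu),\,L(\lambda)\bigr).$$
This complex is the direct product of components indexed by the weights $\nu\leq\mu$ of $\Lambda\fn^-\otimes L(\mu)$. The $\nu$-component of the coboundary of a cochain depends only on its components with indices $\geq\nu$. The part of the differential which preserves $\nu$ is the differential of
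$$\Hom\bigl(C_\bullet(\fn^-,L(\mu))_\nu,\ C^\bullet(\fn^+,L(\lambda))_\nu\bigr).$$
By Theorem~\ref{thmparity}, the cohomology of this complex lies in degrees congruent to $p(\lambda-\mu)+\ell(\lambda)+\ell(\mu)$, whatever $\nu$ is.

The map in the lemma is induced by the projection to the component $\nu=\mu$. Take a cocycle of this component which represents a non-zero class of degree $n$. Extend it to the other components by induction on $\htt(\mu-\nu)$. The obstructions are cohomology classes of degree $n+1$, so they vanish by parity.
\end{proof}

\subsection{}
\begin{cor}{corlift}
Let $Y\to L(\lambda)$ be a morphism in $\cD$, and let $\DS_y(Y)$ vanish in depth $<d$. Let $v\in\DS_y(Y)$ be a non-zero homogeneous vector of depth $d$. For every $D$ there are a $D$-good weight $\mu$ of depth $d$ and a morphism $L(\mu)[-n]\to L(\lambda)$ which sends the top class to the image of $v$.
\end{cor}
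\begin{proof}
The integral vectors $(k_\beta)$ with all coordinates large are Zariski dense. So, by Proposition~\ref{propgood}, we can choose the highest weight of the Verma module in Lemma~\ref{lemlift} to be $D$-good. By Lemma~\ref{lemext}, the composite morphism to $L(\lambda)$ factors through the shift of the simple quotient.
\end{proof}

\subsection{Semisimplicity}\label{semisimple}
Fix $D\geq0$ and put $L:=L(\lambda)$. For $X\in\cD$ let $F(X)$ be the part of $\DS_y(X)$ of depth at most $D$. It is finite-dimensional, and $\fg_y$ acts on it as long as the depth stays at most $D$.

Call $X$ {\em good} if it is a finite direct sum of shifts of modules $L(\mu)$, with $\mu$ a $D$-good weight of depth between $0$ and $D$. For two such weights $\mu,\mu'$, consider a map $F(L(\mu))\to F(L(\mu'))$ induced by a morphism between shifts. By the definition of a good weight, it is zero if it kills the top class, and is bijective otherwise.

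Consider the diagrams
$$X\xrightarrow{\ f\ }L\xrightarrow{\ g\ }X'$$
in which $X,X'$ are good and $F(gf)$ is bijective. The diagram with $X=X'=0$ is one of them, and always $\dim F(X)\leq\dim F(L)$. Choose a diagram with $\dim F(X)$ maximal. We claim that $F(f)$ is bijective.

We have $F(L)=\operatorname{Im}F(f)\oplus K$, where $K:=\operatorname{Ker}F(g)$. Suppose that $K\neq0$. Let $d$ be the minimal depth occurring in $K$, and let $v\in K$ be a non-zero homogeneous vector of depth $d$.

Complete $g$ to a distinguished triangle $Y\to L\to X'$. Since $F(g)$ is surjective, $F(Y)=K$. By Corollary~\ref{corlift} there is a morphism $f_1:X_1\to L$, where $X_1$ is a shift of a simple module with a $D$-good highest weight, which sends the top class to $v$.

Next, let $Y'$ be the cone of $f$. Since $F(f)$ is injective, the map $K\to F(Y')$ is bijective. By~\ref{duality}, $\DS_x(Y'^\vee)$ vanishes in depth $<d$, and it contains a homogeneous vector of depth $d$ which pairs non-trivially with $v$. Apply Corollary~\ref{corlift} for $x$ to this vector and to the morphism $Y'^\vee\to L^\vee=L$. Dualizing, we get a morphism $g_1:L\to X_1'$ with $F(g_1)v\neq0$, where $X'_1$ is a shift of a simple module with a $D$-good highest weight.

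The map $F(g_1f_1)$ does not kill the top class, so it is bijective. The map $F(gf_1)$ kills the top class, so it is zero. Hence the diagram
$$X\oplus X_1\to L\to X'\oplus X'_1$$
induces on $F$ a block triangular map with bijective diagonal blocks. This contradicts the maximality of $\dim F(X)$, and the claim follows.

Put $V:=\DS_y(L)$, and let $V^{\rm sing}$ be the space of singular vectors. The claim shows that
$$V=V^{\rm sing}\oplus\fu_y^-V$$
in depth at most $D$, and hence in every depth. By induction on the depth, $V$ is generated by singular weight vectors. If the submodule generated by one of them were not simple, it would contain a non-zero singular vector lying in $\fu_y^-V$. So $V$ is a sum of simple highest weight modules. This proves Theorem~\ref{thmmain} (i).

\subsection{Purity}
Keep the notation of~\ref{semisimple}. The singular vectors of $F(L)$ are spanned by the images of the top classes of the summands $L(\mu)[-n]$ of $X$. Such an image has parity $n+p(\lambda-\mu)$. It is non-zero, so the composite morphism $M(\mu)[-n]\to L$ is non-zero. Thus $H^n(\fn^+,L)_\mu\neq0$, and by Theorem~\ref{thmparity} the parity of the image is $\ell(\lambda)+\ell(\mu)$.

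Two weights in $\lambda+Q$ which are orthogonal to $S$ have the same restriction to $\fh_y$ exactly when they differ by an element of $\ZZ S$. By the argument for~(\ref{lshift}), $\ell(\mu)$ modulo $2$ depends only on this restriction. This proves Theorem~\ref{thmmain} (ii).\qed

\subsection{Proof of Corollary~\ref{cormain}}\label{proofcor}
(i) The supercharacter of $\DS_y(L(\lambda))$ is the restriction of the supercharacter of $L(\lambda)$. By triangularity, it has a unique expansion in the supercharacters of simple highest weight $\fg_y$-modules. By purity there are no cancellations in this expansion, and by semisimplicity it determines the module. The second assertion holds because the top class is a non-zero singular vector.

(ii) By~\cite{GK}, Theorem 0.4.3 (iii), the root $\beta$ lies in a set of simple roots obtained from $\Sigma$ by isotropic reflexions. By Section 2 of~\cite{GK}, in type I this holds for every isotropic root. The module $L(\lambda)$ is a non-critical highest weight module for the new set of simple roots. Apply Theorem~\ref{thmmain} with $S=\{\beta\}$.

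(iii) We can assume $y\neq0$. By~\cite{DS}, the element $y$ is conjugate under the even group of $\dot\fg$ to $\sum_{\beta\in S}e_\beta$, where $S$ is a linearly independent set of mutually orthogonal isotropic roots. Such a set lies in a set of simple roots of $\dot\fg$. For the classical series this is seen from the form of $S$ in the proof of Lemma~\ref{lemh}, and for the exceptional superalgebras $|S|=1$.

The even group acts on the vacuum module. This module is a highest weight module for the affine extension of any set of simple roots of $\dot\fg$, and its highest weight is orthogonal to $S$. So Theorem~\ref{thmmain} and (i) apply.\qed

\medskip
The same conjugation shows that Theorem~\ref{thmmain} covers a finite-dimensional simple module over $\fg$ of type (Fin) and an arbitrary odd $y$ with $[y,y]=0$.

\section{Examples}\label{secex}

\subsection{The recursion for $A(1|0)$}
Let $\Sigma=\{\beta_1,\beta_2\}$ consist of isotropic roots, with $(\beta_1,\beta_2)=1$ and $\slp(\beta_1)>\slp(\beta_2)$. Take $\lambda$ with $(\lambda,\beta_1)=0$ and $(\lambda,\beta_2)=1$, so that $\dim L(\lambda)=3$. Formula~(\ref{w}) gives $w_{\lambda,\lambda-\beta_1-\beta_2}=-1$, and~(\ref{recursion}) gives
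$$P_{\lambda,\lambda-\beta_1}=-q,\qquad P_{\lambda,\lambda-\beta_1-\beta_2}=0,\qquad P_{\lambda,\lambda-\beta_1-2\beta_2}=-q.$$
The two classes in $H_1$ are the relations $f_1v_\lambda=0$ and $f_2f_1f_2v_\lambda=0$. The values of $\ell$ at $\lambda$, $\lambda-\beta_1$ and $\lambda-\beta_1-2\beta_2$ are $2$, $0$ and $0$, in agreement with Theorem~\ref{thmparity}.

\subsection{The standard module over $\fosp(3|2)$}
Let $\Sigma=\{\delta_1-\varepsilon_1,\varepsilon_1\}$, $S=\{\delta_1-\varepsilon_1\}$ and $(\varepsilon_1,\varepsilon_1)=1$, so that $\rho=\frac12(\varepsilon_1-\delta_1)$. For $\lambda=\delta_1$, the space $\DS_y(L(\lambda))$ is spanned by the vector of weight $0$. We have $\ell(\delta_1)=1$ and $\ell(0)=4$. By Theorem~\ref{thmmain} (ii), this vector and the highest weight vector have opposite parities, as they should.

\subsection{Remark}
The simplicity of $L(\lambda)$ is essential. Let $(\mu,S)=0$, and induce the one-dimensional module of weight $\mu$ from the parabolic subalgebra attached to $S$. As a module over $\CC y$, the result is $U(\fu^-)$. So $\DS_y$ takes it to the Verma module over $\fg_y$ whose highest weight is the restriction of $\mu$. This module is usually not semisimple when $\mu$ is integral.

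\end{document}
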